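\documentclass[12pt,a4paper]{article}
\usepackage[width=18cm,height=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bd}{\mathbb{D}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\cf}{\mathscr{F}}
\newcommand{\cg}{\mathscr{G}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\title{\bf Directed closed currents with nowhere dense support\\
and a holomorphic Sacksteder theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cf$ be a holomorphic foliation on a complex surface, with arbitrary singularities, and let $T$ be a diffuse positive closed current directed by $\cf$ whose support is nowhere dense. We prove that the holonomy relation of $T$ has cost one. The same holds for transversely holomorphic foliations of codimension one. This has the following consequences.

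1) On a compact K\"ahler surface, $T$-almost every leaf with finitely generated fundamental group is a compact Riemann surface minus a finite set. In particular almost no leaf is a disc.

2) An exceptional minimal set whose leaves carry non-constant harmonic functions of finite energy has no transverse invariant measure.

3) If $\cf$ has singularities, all hyperbolic, no entire curve, and generic leaves of finite genus, then the unique ergodicity theorem of Dinh-Nguy\^en-Sibony only requires the absence of invariant curves.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The ergodic theory of singular holomorphic foliations rests on the following result.

\begin{Thm}[Dinh-Nguy\^en-Sibony \cite{DNS}]\label{thm:DNS}
Let $\cf$ be a holomorphic foliation on a compact K\"ahler surface, all of whose singularities are hyperbolic. If $\cf$ directs no positive closed current, it directs exactly one positive $dd^c$-closed current of mass $1$. If $\cf$ directs a non-zero positive closed current without mass on invariant curves, then all its directed positive $dd^c$-closed currents are closed.
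\end{Thm}

One therefore wants to know which foliations direct a positive closed current that is {\sl diffuse}, i.e. gives no mass to any leaf. Locally this depends on the singularity. Near the origin, the field $z\frac{\partial}{\partial z}+\lambda w\frac{\partial}{\partial w}$ directs no such current when $\lambda\notin\br$. When $\lambda\in\br^*$, each Levi-flat hypersurface $|w|=a|z|^\lambda$ carries one. Chen \cite{Chen20} studied the Lelong numbers of directed harmonic currents in this non-hyperbolic case. The global existence of diffuse closed currents is a problem of Dinh-Sibony \cite[Section~3]{DS}.

For transversely holomorphic foliations of compact manifolds, Ghys conjectured that a diffuse transverse invariant measure forces the existence of an invariant transverse metric, see \cite{Touzet}. The following result points in this direction.

\begin{Thm}[Touzet \cite{Touzet}]
Let $\cf$ be a holomorphic foliation on a compact K\"ahler surface which directs a non-zero diffuse positive closed current. If $\cf$ has no singularity, it is transversely Hermitian. If $\cf$ has singularities, all hyperbolic, then its normal bundle satisfies $c_1(N_\cf)^2<0$.
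\end{Thm}

Touzet notes that no example of the second kind is known. His proof uses the Hodge index theorem and does not apply when $c_1(N_\cf)^2<0$.

The present paper studies the problem by a dynamical method, which works for all singularities. It concerns currents with nowhere dense support, such as those carried by Levi-flat sets or by transversely Cantor sets.

A directed closed current amounts to a measure $\mu$ on transversals, invariant under holonomy. On a Borel subset $A$ of a transversal, with $0<\mu(A)<\infty$, consider the relation ``to lie on the same leaf''. Its {\sl cost} is the infimum of $\sum\mu(A_i)$ over all families of holonomy maps, restricted to Borel sets $A_i\subset A$, which generate this relation \cite{Gab00}. If the classes are infinite, the cost is at least $\mu(A)$. We say that the holonomy relation has {\sl cost one} if its cost is at most $\mu(A)$ for every such $A$.

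\begin{Thm}\label{thm:main}
Let $\cf$ be a singular holomorphic foliation on a complex surface, or a transversely holomorphic foliation of complex codimension one on any manifold. Let $\mu$ be a transverse invariant measure without atoms and with nowhere dense support. Then the holonomy relation has cost one.
\end{Thm}

Nothing is assumed about compactness, singularities or the regularity of $\mu$. The condition on the support is necessary. Indeed, a compact irreducible quotient of the bidisc carries a foliation which directs a smooth closed current and whose generic leaves are discs. For nowhere dense supports such leaves are excluded.

\begin{Thm}\label{thm:leaves}
Let $\cf$ be a holomorphic foliation with arbitrary singularities on a compact K\"ahler surface. Let $T$ be a diffuse directed positive closed current with nowhere dense support. Then $T$-almost every leaf with finitely generated fundamental group is biholomorphic to a compact Riemann surface minus a finite set.
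\end{Thm}

In real codimension one, Sacksteder \cite{Sacksteder} proved that an exceptional minimal set of a $C^2$ foliation contains a leaf with contracting holonomy. Hence it carries no transverse invariant measure. In complex codimension one, the circles invariant under an irrational rotation show that a condition on the leaves is needed. Recall that a Riemannian manifold is in the class $O_{HD}$ if all its harmonic functions with finite Dirichlet integral are constant.

\begin{Thm}\label{thm:sacksteder}
Let $M$ be a compact, saturated, nowhere dense set of a transversely holomorphic foliation of complex codimension one. For every transverse invariant measure on $M$ without atoms, almost every leaf is in $O_{HD}$.

In particular, if $M$ is minimal, is not a single leaf, and has at most countably many leaves in $O_{HD}$, then $M$ carries no transverse invariant measure.
\end{Thm}

In the last situation, the theorem of Deroin-Kleptsyn \cite{DK} gives a unique harmonic measure on $M$ and a negative Lyapunov exponent. Returning to Theorem~\ref{thm:DNS}, we obtain the following.

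\begin{Cor}\label{cor:UE}
Let $\cf$ be a holomorphic foliation on a compact connected K\"ahler surface. Assume that
\begin{enumerate}
\item the singular set is non-empty and consists of hyperbolic points;
\item there is no invariant compact curve and no non-constant entire curve tangent to $\cf$;
\item at most countably many leaves have infinite genus.
\end{enumerate}
Then $\cf$ directs no non-zero positive closed current. Hence it directs a unique positive $dd^c$-closed current of mass $1$.
\end{Cor}

The main tool is a Zassenhaus lemma, Theorem~\ref{thm:zassenhaus}. Near a boundary point of the support, the iterated commutators of two holonomy maps close to the identity eventually become {\sl equal} to the identity. That such commutators converge to the identity is due to Ghys \cite{Ghys}. Maps close to the identity are produced by a pigeonhole argument, as in Deroin-Kleptsyn-Navas \cite{DKN}. The passage from commutation relations to cost one adapts an argument of Gaboriau \cite{Gab00}.

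These results fall short of a classification of diffuse closed currents. We do not describe the currents of cost one, nor those whose support has interior points. In particular we do not know how to remove the third assumption of Corollary~\ref{cor:UE}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}\label{sect-background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Cover the regular part of $\cf$ by countably many flow boxes. Identify the disjoint union of their transversals with an open set $\Sigma\subset\bc$. The holonomy pseudogroup $\Gamma$ is a countably generated pseudogroup of univalent maps of $\Sigma$. Let $\cR\subset\Sigma\times\Sigma$ be its orbit relation.

In a flow box with plaques $P_\alpha$, a directed positive closed current has the form $\int[P_\alpha]\,d\mu(\alpha)$, where $\mu$ is a $\Gamma$-invariant Radon measure. Throughout, $\mu$ has no atoms and $K\subset\Sigma$ denotes its support. We write $B(x,r)$ for the disc of centre $x$ and radius $r$, and $\bd_r:=B(0,r)$.

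\begin{Lem}\label{lem:no-contraction}
No element of $\Gamma$ maps a Jordan domain $D\Subset\Sigma$ meeting $K$ into a compact subset of $D$. An element of $\Gamma$ which fixes $x\in K$ with derivative $1$ is the identity near $x$.
\end{Lem}
\begin{proof}
In the first case the iterated images of $D$ shrink to a point and all have mass $\mu(D)>0$. This gives an atom.

In the second case, if the germ is not the identity, its attracting and repelling petals cover a punctured neighbourhood of $x$. Compact subsets of the petals are mapped into arbitrarily small neighbourhoods of $x$, so they have no mass. Hence $x\notin K$.
\end{proof}

We recall what is needed about cost, see \cite{Gab00,KM}. Null sets are ignored. For a Borel set of pairs $\Phi\subset\cR$, put
\[
\mm(\Phi):=\int\#\{y:(x,y)\in\Phi\}\,d\mu(x).
\]
If $p,q$ are Borel maps with graphs in $\cR$, the invariance of $\mu$ gives $\mm\big((p\times q)(\Phi)\big)\leqslant\mm(\Phi)$.

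\begin{Def}
A {\sl relation} is a Borel equivalence relation $S\subset\cR$ on a Borel set of finite measure, called its {\sl base}. Its cost is the infimum of $\mm(\Phi)$ over the sets $\Phi$ which generate it. A {\sl section} of $S$ is a Borel subset of the base meeting every class. The {\sl excess} of $S$ is
\[
e(S):=\inf\{\cost(S|_Y):Y\text{ is a section of }S\}.
\]
\end{Def}

Joining each point of the base $B$ to a section gives $\cost(S)\leqslant\mu(B)+e(S)$. So for Theorem~\ref{thm:main} it suffices to prove $e(\cR|_A)=0$.

A relation whose classes are infinite has sections of arbitrarily small measure. Consequently, if all classes have at least $\ell$ points, there is a section of measure at most $2\mu(B)/\ell$. It also follows that $e(S)=0$ if the classes are finite, or if $S$ is generated by one partial bijection.

\begin{Lem}\label{lem:excess}
Let $S$ be a relation with base $B$.
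\begin{enumerate}[(1)]
\item If $A\subset B$, then $e(S|_A)\leqslant e(S)$.
\item Let $\Phi_0\subset\Phi\subset\cR\cap(B\times B)$, and suppose that each pair of $\Phi$ is $(S\times S)$-equivalent to a pair of $\Phi_0$. Then the relation generated by $S$ and $\Phi$ has excess at most $e(S)+\mm(\Phi_0)$.
\item Let $S'$ be a relation with base $B'\subset B$, and let $Z\subset B'$ be a section of $S\cap S'$. Then the relation generated by $S$ and $S'$ has excess at most $e(S)+e(S')+\mu(Z)$.
\item Let $S_1,S_2,\dots$ be relations with base $B$, and let $Z_n$ be a section of $S_n\cap S_{n+1}$. Then they generate a relation of excess at most $\sum_n\big(e(S_n)+\mu(Z_n)\big)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Take a section $Y$ of $S$ and a generating set of $S|_Y$ which nearly realize $e(S)$. Let $p:B\to Y$ be a Borel map with graph in $S$.

For (1), keep the classes which meet $A$, and push $Y$ and the generating set into $A$ by a Borel map with graph in $S$. For (2), add the pairs $(p\times p)(\Phi_0)$. For (3), choose $Y'$ and $p'$ for $S'$ in the same way, use the section $Y\cup Y'$, and add the pairs $(p(z),p'(z))$ for $z\in Z$. For (4), do this for every two consecutive relations.
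\end{proof}

In this article, $C$ and $\kappa$ denote positive constants which may change from line to line, and $\lesssim$ denotes an inequality up to such a constant. In Sections \ref{sect-identity} to \ref{sect-zassenhaus} these constants are absolute.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Maps close to the identity}\label{sect-identity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Write $[f,g]:=f^{-1}g^{-1}fg$. Here is the Zassenhaus lemma.

\begin{Thm}\label{thm:zassenhaus}
Let $u_0,u_1,\dots$ be elements of $\Gamma$ which converge uniformly to the identity on a disc, and which satisfy $u_{j+1}=[u_j,u_{j-1}]$ there. If the disc contains a boundary point of $K$, then $u_j=\id$ on it for some $j$.
\end{Thm}

The proof occupies Sections \ref{sect-boundary} and \ref{sect-zassenhaus}. It uses three classical facts.

\begin{Lem}\label{lem:zeros}
Let $F$ be holomorphic on $\bd_{100}$, with $|F|\leqslant1$ and $\sup_{\bd_2}|F|\geqslant e^{-N}$, where $N\geqslant1$. Then $F$ has $\lesssim N$ zeros in $\bd_{50}$. If $z\in\bd_{40}$ is at distance at least $d\in(0,\frac12]$ from them, then
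\[
|F(z)|\geqslant d^{\,CN},\qquad |F'(z)/F(z)|\lesssim N/d.
\]
\end{Lem}
\begin{proof}
The count follows from Jensen's formula. Write $F=G\prod(z-z_i)$, the product being over these zeros. Then $|G|\leqslant1$, and $|G|\geqslant e^{-CN}$ at some point of $\bd_2$. Apply Harnack's inequality to $-\log|G|$ on $\bd_{50}$.
\end{proof}

\begin{Lem}[Newton's formula]\label{lem:newton}
Put $\nabla\varphi(t):=\varphi(t+1)-\varphi(t)$. If $\varphi$ is holomorphic on $B(t,L)$ with $|\varphi|\leqslant1$, and $1\leqslant J\leqslant L/10$, then
\[
\Big|\varphi'(t)-\sum_{k=1}^J\frac{(-1)^{k-1}}{k}\nabla^k\varphi(t)\Big|\leqslant2^{-J}.
\]
\end{Lem}
\begin{proof}
The left side is $J!$ times the modulus of the divided difference of $\varphi$ at $t,t,t+1,\dots,t+J$. By Cauchy's formula it is at most $J!\,(L-J)^{-J}$.
\end{proof}

The third fact is Neishtadt's embedding theorem \cite{Neishtadt}. It is also \cite[Theorem~IX.7.6]{HLW}, applied to Euler's method.

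\begin{Lem}\label{lem:log}
Let $f$ be holomorphic on $B(x,r)$ with $|f-\id|\leqslant\alpha r$, where $\alpha$ is small. There is a holomorphic vector field $v$ on $B(x,r/2)$, with $|v|\leqslant2\alpha r$, whose time-one map differs from $f$ by at most $re^{-\kappa/\alpha}$ on $B(x,r/4)$.
\end{Lem}

We call $v$ a {\sl logarithm} of $f$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{One commutator near the boundary of the support}\label{sect-boundary}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We argue with sequences, whose index is omitted, and we pass to subsequences freely. The first lemma treats a disc on which a map and a commutator both look like translations.

\begin{Lem}\label{lem:core}
There is no sequence of discs $B=B(x,r)$ with $x\in K$, and of maps $f,g\in\Gamma$ equal to $\id+o(r)$ on $B(x,2r)$, such that $c:=[f,g]$ and $f$ satisfy the following conditions.
\begin{enumerate}[(1)]
\item The set $K\cap B$ lies within distance $o(r)$ of a half-plane whose boundary contains $x$.
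\item On $B$, one has $f-\id=(f(x)-x)(1+o(1))$ and $c-\id=(c(x)-x)(1+o(1))$.
\item The numbers $\alpha:=|f(x)-x|/r$ and $\gamma:=|c(x)-x|/r$ satisfy $\alpha>0$ and $\gamma\geqslant\exp(-\alpha^{-1/2})$.
\end{enumerate}
\end{Lem}
\begin{proof}
A logarithm $v$ of $f$ equals $(f(x)-x)(1+o(1))$ on $B(x,r/4)$. So $t=\int_x^z d\zeta/v(\zeta)$ is a coordinate there, and it is asymptotically affine. Its range contains $\{|t|\leqslant L\}$, where $L:=1/(5\alpha)\to\infty$. In this coordinate
\[
f(t)=t+1+O(e^{-\kappa L}),\qquad g(t)=t+\varphi(t),\qquad \varphi=o(L).
\]
Put $\theta:=-(c(x)-x)/(f(x)-x)$, so that $|\theta|\geqslant e^{-\sqrt{5L}}$. For $|t|\leqslant4L/5$, the identity $fg=gfc$ gives
\[
-\nabla\varphi(t)+O(e^{-\kappa L})=fg(t)-gf(t)=(c(t)-t)(1+o(1)).
\]
Hence $\nabla\varphi=\theta(1+o(1))$. Since $\varphi'=o(1)$, we have $\theta\to0$.

For $|t|\leqslant L/2$ and $k\leqslant L/50$, Cauchy's estimates for $\nabla\varphi$ give $|\nabla^k\varphi(t)|\leqslant2|\theta|\,(k-1)!\,(5/L)^{k-1}$. By Lemma~\ref{lem:newton},
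\begin{equation}\label{eq:phi}
\varphi'=\theta(1+o(1))\qquad\text{on }\{|t|\leqslant L/2\}.
\end{equation}

We now iterate $g$, and use $f$ to come back. On $\{|t|\leqslant L/100\}$ define
\[
F_0=\id,\qquad F_{k+1}=f^{-n_k}\,g\,F_k,
\]
where $n_k$ is the integer part of ${\rm Re}\,g(F_k(0))$. Stop at the first $k$ for which $k|\theta|\geqslant\frac1{10}$ or $|F_k(0)|\geqslant\frac{L}{1000}$.

By \eqref{eq:phi}, each step multiplies the derivative by $1+\theta+o(\theta)$. Each step moves the image of $0$ by $o(L)$, and ${\rm Re}\,F_k(0)=O(1)$. In particular the maps are defined up to the stopping time. At that time, $t\mapsto F_k(Lt)/L$ converges along a subsequence to
\[
A(t)=\lambda t+ib,\qquad b\in\br,\quad|\log\lambda|\leqslant\tfrac1{10},\quad|b|\leqslant\tfrac1{1000},
\]
and one of these two inequalities is an equality.

Let $K_\infty$ be a Hausdorff limit of $K$ in the coordinate $t/L$. The $f$-orbit of $x$ shows that $K_\infty$ contains $[-\frac12,\frac12]$. By (1), $K_\infty$ lies on one side of the real axis, say below it.

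Both $A([-\frac1{200},\frac1{200}])$ and $A^{-1}(0)=-ib/\lambda$ lie in $K_\infty$. The first fact gives $b\leqslant-|{\rm Im}\,\lambda|/200$ and the second gives $b\geqslant0$. Thus $b=0$ and $\lambda=e^{\pm1/10}$. Then $F_k$ or its inverse maps $\{|t|<L/200\}$ into a compact subset of itself. This contradicts Lemma~\ref{lem:no-contraction}.
\end{proof}

Consider the disc of Theorem~\ref{thm:zassenhaus}. Take a point outside $K$ close to the given boundary point, and a point of $K$ nearest to it. After an affine change of coordinate, we may assume that the disc contains $\bd_{10^7}$ and that
\begin{equation}\label{eq:exterior}
\text{$0\in K$ lies on the boundary of an open disc disjoint from $K$.}
\end{equation}

Call a sequence in $\Gamma$ {\sl small} if it converges to the identity uniformly on each compact subset of $\bd_{10^7}$. Products and inverses of small sequences are small. Put $\|f\|:=\sup_{\bd_1}|f-\id|$. By the three circles theorem, the terms of a small sequence eventually satisfy
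\begin{equation}\label{eq:circles}
|f-\id|\leqslant\|f\|^{1/2}\ \text{ on }\bd_{1000},\qquad |f'-1|,\ |f''|\leqslant\|f\|^{1/2}\ \text{ on }\bd_{900}.
\end{equation}
Note also that on a given disc, $[f,g]-\id$ is bounded by a constant times the supremum of $|f-\id|$ on a slightly larger disc. The same holds with $g$ in place of $f$.

\begin{Prop}\label{prop:commutator}
Assume \eqref{eq:exterior}. Let $f,g$ be small sequences with $\|f\|,\|g\|\leqslant\delta\to0$. Then eventually
\[
\|[f,g]\|\leqslant\exp(-\delta^{-1/100}).
\]
\end{Prop}
\begin{proof}
Put $N:=\delta^{-1/100}$ and $c:=[f,g]$. Suppose that $\|c\|\geqslant e^{-N}$ along a subsequence. Then $\sup_{\bd_2}|c^{\pm1}-\id|\geqslant e^{-N}$, and Lemma~\ref{lem:zeros} applies, with $2N$ in place of $N$, to $f-\id$, $g-\id$ and $c^{\pm1}-\id$. Let $Z$ be the set of fixed points in $\bd_{50}$ of one of $f,g,c$. Then $\#Z\lesssim N$.

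Let $\rho_f$ be the minimum of $\frac12$ and of the distance from $0$ to the fixed points of $f$. Define $\rho_g$ similarly. After exchanging $f$ and $g$, which inverts $c$, assume $\rho:=\rho_f\geqslant\rho_g$. If $\rho=0$, then $c$ is tangent to the identity at $0$, contrary to Lemma~\ref{lem:no-contraction}. So $\rho>0$, and by \eqref{eq:circles}
\begin{equation}\label{eq:displacement}
|f-\id|,\ |g-\id|\lesssim\delta^{1/2}\rho\qquad\text{on }\bd_{100\rho}.
\end{equation}

\medskip
{\sl Step 1: $\rho$ is extremely small.} By Lemma~\ref{lem:zeros}, on $\bd_{\rho/N^2}$ one has
\[
f-\id=f(0)\big(1+O(1/N)\big),\qquad|f'-1|\lesssim N|f(0)|/\rho.
\]
For $0\leqslant k\leqslant\rho/(4N^2|f(0)|)$, it follows that $(f^k)'=1+o(1)$ on $\bd_{\rho/(4N^2)}$. The points $f^k(0)$ advance in a nearly constant direction, by steps $\lesssim\delta^{1/2}\rho$, over a length $\gtrsim\rho/N^2$. So one of them, $x$, is at distance at least $\rho/N^4$ from $Z$.

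Take $r:=\rho/N^6$. Condition (1) of Lemma~\ref{lem:core} follows from \eqref{eq:exterior}, transported by $f^k$. Condition (2) follows from Lemma~\ref{lem:zeros}. By \eqref{eq:displacement}, $f$ and $g$ are $\id+O(N^{-44}r)$ near $x$. Therefore condition (3) fails eventually. Put $\ell:=\log(1/\rho)$. Since $\gamma\geqslant(\rho/N^4)^{CN}$, we get
\[
N^{22}\lesssim\alpha^{-1/2}\lesssim N(\ell+\log N).
\]
Hence $\ell\geqslant N^{20}$ and $\alpha\geqslant\ell^{-3}$. In particular $|f(0)|\geqslant\rho\,\ell^{-4}$.

\medskip
{\sl Step 2: $f$ is nearly a rotation, and $c$ is nearly trivial.} Let $p$ be a fixed point of $f$ with $|p|=\rho$, and put $\lambda:=f'(p)$. Since $f(0)=-(\lambda-1)p+O(\rho^2)$, we have $|\lambda-1|\geqslant\ell^{-5}$. Lemma~\ref{lem:no-contraction}, applied to $f^{\pm1}$ and $B(p,2\rho)$, gives $|\lambda|=1+O(\rho)$. So
\[
\lambda=e^{i\theta}\big(1+O(\rho)\big),\qquad\theta\in\br,\quad\ell^{-6}\leqslant|\theta|\lesssim\delta^{1/2}.
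\]
For $0\leqslant k\leqslant10/|\theta|$ and $z\in B(p,60\rho)$, it follows that
\begin{equation}\label{eq:rotation}
f^k(z)=p+e^{ik\theta}(z-p)+O(\rho^2\ell^6).
\end{equation}
One of these iterates sends any given point with $2\rho\leqslant|z-p|\leqslant50\rho$ into the disc of \eqref{eq:exterior}. So this annulus does not meet $K$. By \eqref{eq:displacement}, the set $K_0:=K\cap B(p,2\rho)$ is invariant under $f$ and $g$.

Let $b$ be the barycentre of $\mu|_{K_0}$. The invariance of $\mu$ gives $f(b),g(b)=b+O(\rho^2)$. Thus $c(b)=b+O(\rho^2)$ and $c'(b)=1+O(\rho^2)$. Consequently
\begin{equation}\label{eq:parabolic}
|c-\id|\lesssim\rho^2,\qquad|c'-1|\lesssim\rho\qquad\text{on }B(p,10\rho).
\end{equation}

\medskip
{\sl Step 3: $c$ does not nearly commute with $f$.} Put $N_2:=|\theta|^{-1/20}$. Then $N\lesssim|\theta|^{-1/50}$ and $N_2\leqslant\ell^{1/3}$. We claim that $\|[c,f]\|\geqslant e^{-N_2}$ eventually.

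Suppose not. In the coordinate $\zeta=z-p$, write $c(\zeta)=\zeta+\sum_{k\geqslant0}a_k\zeta^k$, and put
\[
A_k:=\max\big(e^{-N_2},|a_0|,\dots,|a_k|\big).
\]
By \eqref{eq:parabolic}, $A_1=e^{-N_2}$. For $k\geqslant2$, let $\tilde c:=c-\sum_{l<k}a_l\zeta^l$. Then $|\tilde cf-f\tilde c|\lesssim A_{k-1}$ for $|\zeta|\leqslant\frac12$, and the coefficient of $\zeta^k$ in $\tilde cf-f\tilde c$ is $(\lambda^k-\lambda)a_k$.

For $2\leqslant k\leqslant N$ one has $|\lambda^k-\lambda|\gtrsim|\theta|$. Therefore
\[
A_k\leqslant C\,2^k|\theta|^{-1}A_{k-1},\qquad\text{and so}\qquad A_k\leqslant e^{-N_2/2}\quad(k\leqslant N).
\]
Moreover $|a_k|\leqslant500^{-k}$ for all $k$, by \eqref{eq:circles}. Hence $\sup_{\bd_2}|c-\id|\leqslant\sum|a_k|3^k<e^{-N}$. This contradiction proves the claim.

\medskip
{\sl Step 4: conclusion.} Lemma~\ref{lem:zeros} now applies to $c-\id$ and $[c,f]-\id$, with $N_2$ in place of $N$. By \eqref{eq:rotation}, some point $x=f^k(0)$ is at distance at least $\rho/N_2^2$ from their zeros. Take $r:=\rho/N_2^4$, and apply Lemma~\ref{lem:core} to the pair $(c,f)$ in place of $(f,g)$.

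Conditions (1) and (2) hold as in Step 1. Near $x$ we have $|f-\id|\lesssim|\theta|\rho=o(r)$, and $|c-\id|\leqslant\rho^{1/2}r$ by \eqref{eq:parabolic}. Thus
\[
0<\alpha\leqslant e^{-\ell/2},\qquad\gamma\geqslant(\rho/N_2^2)^{CN_2}\geqslant e^{-\ell^2}.
\]
So condition (3) holds as well, which is impossible.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Iterated commutators}\label{sect-zassenhaus}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove Theorem~\ref{thm:zassenhaus} by contradiction. Assume \eqref{eq:exterior}, and suppose that no $u_j$ is the identity. For large $j$ put
\[
h:=u_j,\qquad\delta:=\|h\|,\qquad N:=\log(1/\delta).
\]
Call a quantity {\sl negligible} if it is eventually bounded by $\exp(-\delta^{-\kappa})$, for some $\kappa>0$ independent of $j$. Multiplying a negligible quantity by $\exp(N^C)$ leaves it negligible.

Let $v$ be a logarithm of $h$, obtained from Lemma~\ref{lem:log} on $\bd_{1000}$. Then $|v|\leqslant2\delta^{1/2}$, and the time-one map of $v$ equals $h$ on $\bd_{250}$ up to a negligible error. It follows that $\sup_{\bd_2}|v|\geqslant\delta/2$. So Lemma~\ref{lem:zeros} applies to $v$.

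\begin{Lem}\label{lem:invariant}
For $a=u_{j-1}$ and $a=u_{j-2}$, the vector field $a^*v-v$ is negligible on $\bd_{10}$.
\end{Lem}
\begin{proof}
First let $a$ be any of $u_{j-1},\dots,u_{j-4}$, and put $w:=a^*v$. Since $\|a^{-1}ha\|\lesssim\delta^{1/2}$, Proposition~\ref{prop:commutator} and \eqref{eq:circles} show that $h$ and $a^{-1}ha$ commute on $\bd_{200}$ up to a negligible error. So do the time-one maps of the flows $\phi_v$ and $\phi_w$.

For $z\in\bd_{100}$, the function
\[
\Phi(s,t):=\phi_v^s\phi_w^t(z)-\phi_w^t\phi_v^s(z)
\]
is holomorphic and bounded by a constant for $|s|,|t|\leqslant\delta^{-1/2}$. It is negligible at the integer points $0\leqslant s,t\leqslant\delta^{-1/4}$. Take $J=\lfloor\delta^{-\kappa}\rfloor$ with $\kappa$ small. Apply Lemma~\ref{lem:newton} in $t$ with $2J$ terms, and then in $s$ with $J$ terms. We find that $\partial_s\partial_t\Phi(0,0)=v'w-w'v$ is negligible.

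Choose a circle $|z|=R\in[20,21]$ at distance at least $N^{-2}$ from the zeros of $v$. On it $|v|\geqslant e^{-N^2}$, so $(w/v)'$ is negligible. Hence there is a constant $\lambda_a$ such that $a^*v-\lambda_av$ is negligible on this circle, and therefore on $\bd_{20}$. Comparing suprema gives $|\lambda_a|^{\pm1}\lesssim1/\delta$.

Now $u_{j-1}=[u_{j-2},u_{j-3}]$ and $u_{j-2}=[u_{j-3},u_{j-4}]$. When $v$ is pulled back successively by the four factors of either commutator, the constants cancel.
\end{proof}

\begin{Lem}\label{lem:no-disc}
For large $j$, there is no disc $B(y,r)\subset\bd_5$ with $r\geqslant\delta$ such that $v$ has no zero in $B(y,2r)$ and
\[
|u_{j-1}-\id|,\ |u_{j-2}-\id|\leqslant r/100\qquad\text{on }B(y,r).
\]
\end{Lem}
\begin{proof}
On such a disc $|v|\geqslant e^{-CN^2}$. Let $\tau$ be a primitive of $1/v$ there. For $a=u_{j-1}$ or $u_{j-2}$, Lemma~\ref{lem:invariant} shows that $\tau\circ a-\tau$ is constant on $B(y,r/2)$ up to a negligible error. Since $h=[u_{j-1},u_{j-2}]$, the number $\tau(h(y))-\tau(y)$ is negligible.

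On the other hand $|h(y)-y|\leqslant r/25$ and $v'=o(1)$. So the trajectory $\phi_v^s(y)$, $0\leqslant s\leqslant1$, stays in $B(y,r/2)$, and $\tau(\phi_v^1(y))-\tau(y)=1$. As $h(y)-\phi_v^1(y)$ is negligible, this is a contradiction.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thm:zassenhaus}]
If $h$ has no fixed point in $\bd_4$, then $|h-\id|\geqslant\delta^C$ on $\bd_2$ by Lemma~\ref{lem:zeros}. So $v$ has no zero in $\bd_2$, and the disc $\bd_1$ contradicts Lemma~\ref{lem:no-disc}. Hence $u_j$ has a fixed point in $\bd_4$ for every large $j$.

Put $a:=u_{j-2}$, $b:=u_{j-1}$, $\eta:=\|a\|$ and $n:=\log(1/\eta)$. Since $b=[a,u_{j-3}]$, both $|b-\id|$ and $|b'-1|$ are $\lesssim\eta^{1/2}$ on $\bd_{100}$. Proposition~\ref{prop:commutator} gives
\begin{equation}\label{eq:gap}
N\geqslant\eta^{-1/300}.
\end{equation}

Let $p\in\bd_4$ be a fixed point of $a$, and put $d:=|b(p)-p|$. We show that $d$ is very small. Suppose $d>0$, and let $m\lesssim n$ be the number of fixed points of $a$ in $\bd_{50}$. The points $b^k(p)$, $0\leqslant k\leqslant m$, are at mutual distances at least $d/2$. So one of them is at distance at least $d/4$ from all these fixed points.

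On the other hand $|ab-ba|\lesssim\delta^{1/2}$ on $\bd_{100}$. Hence $a$ moves each of the points $b^k(p)$ by at most $Cn\delta^{1/2}\leqslant\delta^{1/3}$. Lemma~\ref{lem:zeros} gives $(d/4)^{Cn}\leqslant\delta^{1/3}$. So in all cases
\[
d\leqslant s^3,\qquad\text{where }s:=e^{-\kappa N/n}.
\]

The field $v$ has $\lesssim N$ zeros in $\bd_{50}$. There are $\gtrsim N/n$ disjoint annuli $\{t<|z-p|<2t\}$ with $s^2\leqslant t\leqslant s$. One of them contains $\lesssim n$ zeros of $v$. It therefore contains a disc $B(y,2r)$ without zeros, with $r:=t/n^2\geqslant\delta$.

On this disc, $a$ and $b$ move points by at most $C\eta^{1/2}t+s^3$. By \eqref{eq:gap} this is $o(r)$, which contradicts Lemma~\ref{lem:no-disc}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cost of the holonomy relation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $K$ is nowhere dense. Let $g_1,\dots,g_q\in\Gamma$, and let $A_i\subset K$ be a compact subset of the domain of $g_i$. Assume that the list contains $(g_i^{-1},g_i(A_i))$ together with $(g_i,A_i)$. Let $\cg$ be the graph on $V:=\bigcup A_i$ whose edges are the pairs $(x,g_i(x))$ with $x\in A_i$. Fix a compact neighbourhood $V'$ of $V$ in $\Sigma$. Constants may now depend on $\cg$ and $V'$.

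\begin{Prop}\label{prop:graph}
The edges of $\cg$ are contained in relations of arbitrarily small excess.
\end{Prop}

\subsection{Growth produces maps close to the identity}

A path of $\cg$ starting at $x$ defines a composition $w$ of the $g_i$ near $x$.

\begin{Lem}\label{lem:subexp}
For each $\theta>0$ there is $C_\theta$ such that $\big|\log|w'(x)|\big|\leqslant C_\theta+\theta n$ for all paths of length at most $n$.
\end{Lem}
\begin{proof}
For small $m>0$ and $x\in V$, let $r_m(x)$ be the least $r$ with $\mu(\overline{B(x,r)})\geqslant m$. This function is $1$-Lipschitz. It is positive because $\mu$ has no atoms. It tends to $0$ uniformly with $m$ because $V\subset K$.

Fix $m$ so small that $g_i(\overline{B(x,r)})\subset\overline{B(g_i(x),e^\theta|g_i'(x)|r)}$ for all $x\in A_i$ and $r\leqslant\max r_m$. The invariance of $\mu$ gives $r_m(g_i(x))\leqslant e^\theta|g_i'(x)|\,r_m(x)$. The same holds for $g_i^{-1}$. So $\log|g_i'(x)|$ differs from $\log r_m(g_i(x))-\log r_m(x)$ by at most $\theta$. Sum along the path.
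\end{proof}

Fix a small $\theta>0$, let $n\to\infty$, and put $\rho:=e^{-4\theta n}$. Call $x\in V$ {\sl rich} if the ball of radius $n$ about $x$ in $\cg$ has at least $e^{50\theta n}$ points.

\begin{Lem}\label{lem:rich}
Fix $\Lambda>1$. For large $n$ and each rich point $x$, there is $h\in\Gamma$ defined on $B(x,\Lambda\rho)$, with $h\neq\id$ and $h-\id=o(\rho)$, uniformly in $x$.
\end{Lem}
\begin{proof}
By Lemma~\ref{lem:subexp} and induction on the length, the map $w$ of a path of length at most $n$ is defined on $B(x,e^{-3\theta n})$. It satisfies $w'=w'(x)(1+o(1))$ there.

The pairs $(w(x),w'(x))$ lie in a set covered by $O(e^{42\theta n})$ sets of diameter $e^{-10\theta n}$. So two paths with $w_1(x)\neq w_2(x)$ give pairs in the same set. Then $h:=w_2^{-1}w_1$ is defined on $B(x,\Lambda\rho)$, and satisfies $h'=1+o(1)$ and $0<|h(x)-x|=O(e^{-9\theta n})$.
\end{proof}

\subsection{Commutation relations lower the cost}

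\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Fix a small $\eta>0$ and put $\eta_j:=4^{-j}\eta$. Divide $\bc$ into squares of side $\rho$ by a grid. Let $W_j$ be the set of points of $V'$ within distance $10\eta_j\rho$ of the grid lines. By averaging over translations, we can choose the grid so that $\sum_j\mu(W_j)\lesssim\eta$. For the squares $Q$ meeting $V$, put
\begin{equation}\label{eq:epsQ}
\epsilon_Q:=\eta\,\mu(Q)+\sum_{j\geqslant0}\mu(Q\cap W_j),\qquad\text{so that}\qquad\sum_Q\epsilon_Q\lesssim\eta.
\end{equation}

Let $G_0$ be the union of the squares containing a rich point. Let $G_{k+1}$ be the union of $G_k$ and of the squares containing a neighbour of a point of $G_k\cap V$. There is $k\leqslant1/\theta$ with $\mu(G_{k+1}\setminus G_k)\lesssim\theta$. Put $G:=G_k$. The edges between $G$ and $V\setminus G$ have measure $\lesssim\theta$.

\medskip
{\sl Step 1: outside $G$.} No point of $V\setminus G$ is rich. So in any subgraph on $V\setminus G$, each vertex is the centre of a ball of radius less than $n$ whose cardinality grows by a factor at most $e^{50\theta}$ when the radius increases by one. Cut the edges leaving this ball, and remove the ball. This cuts $\lesssim\theta$ edges per removed vertex.

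The set $V$ has a finite Borel partition into sets whose points are at mutual distances greater than $2n+2$ in $\cg$, see \cite{KM}. Use the remaining vertices of these sets successively as centres. After cutting edges of measure $\lesssim\theta$, we are left with finite components on $V\setminus G$. They form a relation of excess $0$.

By Lemma~\ref{lem:excess}(2), it remains to find a relation with base $G$ and excess $\lesssim\eta$ which contains all edges inside $G$.

\medskip
{\sl Step 2: a map in each square.} Fix a large constant $C_0$, depending only on $\cg$. Apply Lemma~\ref{lem:rich} with $\Lambda$ large in terms of $\theta$ and $C_0$, and conjugate at most $k$ times by the $g_i$. For each square $Q\subset G$ we obtain $h_Q\in\Gamma$, defined on the concentric disc of radius $C_0\rho$, with $h_Q\neq\id$ and $h_Q-\id=o(\rho)$.

Let $S$ be the relation on $G$ generated by the pairs $(x,h_Q(x))$ lying in $Q\times Q$. Then $e(S)=0$.

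We shall use the following remark three times. Let $\psi\in\Gamma$, $\psi\neq\id$, satisfy $|\psi-\id|\leqslant2\eta_j\rho$ on the disc of radius $4\rho$ concentric with $Q$. Let $P_0\subset P\subset Q$ be Borel sets with $\psi(P\setminus P_0)\subset P$. Then the relation on $P$ generated by the pairs $(x,\psi(x))$, $x\in P\setminus P_0$, has a section of measure at most
\begin{equation}\label{eq:marker}
\mu(P_0)+C\eta_j\,\mu(Q).
\end{equation}
Indeed, a class which misses $P_0$ is infinite or is a periodic orbit. The fixed points in $Q$ form a finite set. Since $|\psi'-1|\lesssim\eta_j$, consecutive displacements along an orbit differ by a factor $1+O(\eta_j)$. So the other periodic orbits have $\gtrsim1/\eta_j$ points.

\medskip
{\sl Step 3: the edges between two squares.} Let $Q,Q'\subset G$ be squares, and let $g=g_i$ send some point of $A_i\cap Q$ into $Q'$. On the disc of radius $10\rho$ concentric with $Q$, put
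\[
u_0:=h_Q,\qquad u_1:=g^{-1}h_{Q'}\,g,\qquad u_{j+1}:=[u_j,u_{j-1}].
\]
Suppose that two maps are within $\alpha$ and $\beta$ of the identity on a disc, and let $\tau\geqslant10(\alpha+\beta)$. By Cauchy's estimates, their commutator is within $C\alpha\beta/\tau$ of the identity on the disc whose radius is smaller by $\tau$. Taking $\tau=2^{-j}\rho$ at step $j$, we see by induction that $|u_j-\id|\leqslant\eta_j\rho$ on the disc of radius $5\rho$.

This disc meets $K$, which is nowhere dense. By Theorem~\ref{thm:zassenhaus} there is $m\geqslant1$ such that $u_0,\dots,u_m\neq\id$ and $u_{m+1}=\id$.

For $j\leqslant m$, let $S_j$ be the relation on $Q$ generated by the pairs $(x,u_l(x))$, $j\leqslant l\leqslant m$, which lie in $Q\times Q$. Then $e(S_m)=0$. For $j<m$ put
\[
\psi:=u_{j+1}u_{j+2}=u_j^{-1}u_{j+1}u_j\neq\id.
\]
If $x\in Q\setminus W_j$, the pairs $(x,u_j(x))$ and $(\psi(x),u_j\psi(x))=(u_{j+1}u_{j+2}(x),u_{j+1}u_j(x))$ are $(S_{j+1}\times S_{j+1})$-equivalent. Apply \eqref{eq:marker} with $P=Q\cap u_j^{-1}(Q)$ and $P_0=P\cap W_j$. Lemma~\ref{lem:excess}(2) gives
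\[
e(S_j)\leqslant e(S_{j+1})+\mu(Q\cap W_j)+C\eta_j\,\mu(Q).
\]
Hence $e(S_0)\lesssim\epsilon_Q$.

Both $S$ and $S_0$ contain the pairs $(x,h_Q(x))$ lying in $Q\times Q$. By \eqref{eq:marker} and Lemma~\ref{lem:excess}(3), adjoining $S_0$ to $S$ increases the excess by $\lesssim\epsilon_Q$.

Finally put $P:=Q\cap g^{-1}(Q')$ and $P_0:=P\cap\big(W_0\cup g^{-1}(W_0)\big)$. For $x\in P\setminus P_0$, the pair $(x,g(x))$ is now equivalent to the pair $(u_1(x),gu_1(x))=(u_1(x),h_{Q'}g(x))$. By \eqref{eq:marker} and Lemma~\ref{lem:excess}(2), adjoining all the pairs $(x,g(x))$, $x\in P$, increases the excess by $\lesssim\epsilon_Q+\epsilon_{Q'}$.

\medskip
Repeat Step 3 for all triples $(Q,Q',i)$, enlarging $S$ each time. Each square occurs in $\lesssim1$ triples. By \eqref{eq:epsQ}, the final relation on $G$ has excess $\lesssim\eta$. Together with Step 1, this gives a relation of excess $\lesssim\theta+\eta$ which contains all edges of $\cg$.
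\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thm:main}]
Let $A\subset K$ have finite measure. Finite classes do not contribute to the excess, so assume that all classes of $\cR|_A$ are infinite. Up to a null set, $\cR|_A$ is an increasing union of relations $R_n$ on $A$, each generated by a graph $\cg$ as above with vertices in $A$.

Fix $\epsilon>0$. The cardinalities of the classes of $R_n$ tend to infinity. After passing to a subsequence, $R_n$ has a section $Z_n$ with $\mu(Z_n)\leqslant2^{-n}\epsilon$. By Proposition~\ref{prop:graph} and Lemma~\ref{lem:excess}(1), there are relations $R_n'\supset R_n$ with base $A$ and $e(R_n')\leqslant2^{-n}\epsilon$.

These relations generate $\cR|_A$, and $Z_n$ is a section of $R'_n\cap R'_{n+1}$. Lemma~\ref{lem:excess}(4) gives $e(\cR|_A)\leqslant2\epsilon$. Thus $e(\cR|_A)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geometry of leaves}
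%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a relation with infinite classes on a probability space, the first $\ell^2$-Betti number satisfies $\beta_1\leqslant\cost-1$, see \cite{Gab02}. So $\beta_1=0$ in the situation of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:leaves}]
Let $Y$ be the union of the hyperbolic leaves which have finitely generated fundamental group and infinite Poincar\'e area. We must show that $T$ has no mass on $Y$. Suppose the contrary.

By a theorem of Chen \cite[Theorem~A]{Chen26}, on a compact K\"ahler manifold, every positive $dd^c$-closed current directed by a foliation by curves with finitely many singularities has finite Poincar\'e mass. So $T$ and the leafwise Liouville measure define a finite measure on the unit tangent bundle of $Y$. As $T$ is closed, this measure is invariant under ${\rm PSL}_2(\br)$.

Consider a leaf of $Y$ which is not simply connected. Along a set of geodesics of positive Liouville measure, its injectivity radius is finite and tends to infinity. By Poincar\'e recurrence, such leaves have measure zero. Hence almost every leaf of $Y$ is a disc, and the action of ${\rm PSL}_2(\br)$ is essentially free.

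Replace $T$ by an ergodic component carried by discs. Its support is still nowhere dense. It has finite Poincar\'e mass, so it has no atoms. Choose a subset $A$ of a transversal, of finite positive measure, whose points on any one leaf are uniformly separated for the Poincar\'e metric. With a Borel choice of unit tangent vectors, $A$ is a cross section of the action.

By Kyed-Petersen-Vaes \cite[Theorem~A]{KPV}, $\beta_1(\cR|_A)$ equals the covolume of $A$ times $\beta_1({\rm PSL}_2(\br))$. The latter is positive, since it is positive for surface groups, which are lattices. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sacksteder}]
A finite cover of $M$ by flow boxes gives a transversal of finite measure, and a graph of bounded degree which generates the holonomy relation. Each component of the graph is roughly isometric to the corresponding leaf. Compact leaves are in $O_{HD}$, so assume that the components are infinite.

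By \cite{Gab05}, the equality $\beta_1=0$ implies that almost no component carries a non-constant harmonic function of finite energy. This property is invariant under rough isometries between graphs of bounded degree and manifolds of bounded geometry \cite{HS}. This proves the first assertion.

If $M$ is minimal and is not a single leaf, each leaf meets the transversal infinitely often. So an invariant measure has no atoms, and it gives no mass to a countable set of leaves. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:UE}]
Suppose that $\cf$ directs a positive closed current $T\neq0$. As there is no invariant curve, every directed positive $dd^c$-closed current is diffuse \cite{DNS}. The contracting holonomy of the separatrices shows that the support of $T$ avoids the singularities. So the boundary $M$ of this support is a non-empty, compact, nowhere dense lamination without singularities.

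The lamination $M$ carries a non-zero directed positive $dd^c$-closed current \cite{FS}. By Theorem~\ref{thm:DNS}, this current is closed. By Theorem~\ref{thm:sacksteder} and the third assumption, $M$ contains a leaf $L\in O_{HD}$ of finite genus.

An open Riemann surface of finite genus in $O_{HD}$ is the complement, in a compact Riemann surface, of a non-empty closed set of zero capacity \cite{SN}. Such a set is not uniformly perfect \cite{Pommerenke}. Since $L$ is hyperbolic by the second assumption, it contains essential annuli of arbitrarily large modulus. So it contains non-contractible loops of arbitrarily small Poincar\'e length.

On the other hand, all leaves of the compact lamination $M$ are hyperbolic, so their Poincar\'e metric is comparable with the K\"ahler metric \cite{Candel}. A short loop therefore lies in a plaque and is contractible. This contradiction shows that $T$ does not exist. Theorem~\ref{thm:DNS} then gives the uniqueness.
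\end{proof}

\end{document}
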